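# Blocks of ℓ-modular representations: finite length for all reductive $p$-adic groups, and reduction to principal blocks for $\mathrm{GL}_m(D)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a non-Archimedean local field of residue characteristic $p$, and let $\ell\neq p$ be a prime. We prove that the blocks of finite length smooth $\overline{\mathbb F}_\ell$-representations of $G$ are determined by reduction mod $\ell$, and also by the integral Bernstein centre. For an inner form $\mathrm{GL}_m(D)$ of a general linear group we list these blocks; the list corrects that of Drevon and Sécherre. We then prove that every block of the category of all smooth $\overline{\mathbb F}_\ell$-representations of $\mathrm{GL}_m(D)$ is equivalent to the principal block of a product of groups of the same kind.

*Mathematics Subject Classification:* 22E50, 20C33.

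*Keywords:* Block, Bernstein centre, Deligne–Lusztig variety, Reduction mod $\ell$, Supercuspidal support.

## 1. Introduction

**1.1.** Let $F$ be a non-Archimedean local field whose residue field has $q$ elements and characteristic $p$, and let $G$ be the group of $F$-points of a connected reductive group. With complex coefficients, Bernstein's theory [Be] gives two decompositions. The blocks of smooth representations are indexed by inertial classes, and the blocks of finite length representations by cuspidal supports.

**1.2.** Fix a prime $\ell\ne p$ and put $R=\overline{\mathbb F}_\ell$. Write $\mathrm{Rep}(G)$ for the category of smooth $R$-representations and $\mathrm{rep}(G)$ for those of finite length. The blocks of $\mathrm{Rep}(G)$ were found by Vignéras [Vi] for general linear groups and by Sécherre and Stevens [SS] for their inner forms. See [HKSS, DF] for recent work on other groups and coefficient rings.

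The work closest to ours is that of Drevon and Sécherre [DS] on $\mathrm{GL}_m(D)$, where $D$ is a central division $F$-algebra. Their Theorem 6.2 gives a list of the blocks of $\mathrm{rep}(G)$. Their Theorem 7.1 identifies each *supercuspidal* block of $\mathrm{Rep}(G)$ with a principal block, that is, a block containing the trivial character. We treat the first problem for every $G$, and the second for every block.

**1.3.** Call two irreducible $R$-representations of $G$ *linked* if both occur in the reduction mod $\ell$ of one integral irreducible $\overline{\mathbb Q}_\ell$-representation.

**Theorem 1.1.** *Let $G$ be any connected reductive group over $F$. For irreducible $R$-representations $\pi,\pi'$ of $G$, the following are equivalent.*

1. *They lie in the same block of $\mathrm{rep}(G)$.*
2. *The centre of the category of smooth $\mathbb Z_\ell[G]$-modules acts on them by the same character.*
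3. *They are joined by a finite chain in which consecutive terms are linked.*

*Each block contains only finitely many irreducible representations.*

The essential input is the finiteness theorem of Dat, Helm, Kurinczuk and Moss [DHKM]. Given that theorem, the equivalence of (1) and (2) is an argument in the manner of Müller [Mü]. Condition (3) is the analogue of Brauer's criterion for finite groups.

**1.4.** Now let $G=\mathrm{GL}_m(D)$, and let $\nu$ be the absolute value of the reduced norm. For a supercuspidal $\rho$, let $\epsilon(\rho)$ be the least $i\geq1$ with $\rho\nu^i\simeq\rho$, and let $s(\rho)$, $q(\rho)$ be the invariants recalled in 4.1. Put
$$g(\rho)=\gcd(\epsilon(\rho),s(\rho)),\qquad o(\rho)=\epsilon(\rho)/g(\rho),$$
and define the formal sums
$$C(\rho)=\sum_{i=0}^{o(\rho)-1}\rho\nu^{is(\rho)},\qquad \Delta(\rho)=\sum_{j=0}^{s(\rho)-1}\rho\nu^j .$$
We call $C(\rho)$ a *cycle*, and we extend $\Delta$ additively to supercuspidal supports.

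**Theorem 1.2.** *For irreducible $R$-representations $\pi,\pi'$ of $\mathrm{GL}_m(D)$, the following are equivalent.*

1. *They lie in the same block of $\mathrm{rep}(G)$.*
2. *$\Delta(\mathrm{scusp}\,\pi)=\Delta(\mathrm{scusp}\,\pi')$.*
3. *One passes from $\mathrm{scusp}\,\pi$ to $\mathrm{scusp}\,\pi'$ by finitely many moves $\mathfrak t+C(\rho)\mapsto\mathfrak t+C(\rho\nu)$.*

Theorem 6.2 of [DS] allows these moves only when $\ell$ divides $q(\rho)-1$, that is, when $C(\rho)=\rho$. It therefore fails exactly for the supports containing a cycle with $1<g(\rho)<\epsilon(\rho)$. We give a counterexample in 4.4. The corrigendum to [DS] concerns a different point, namely projective envelopes.

**1.5.** Our last result establishes, for all inner forms of general linear groups, the principle of Dat [D3] in the form recalled in the introduction of [DS].

**Theorem 1.3.** *Every block of $\mathrm{Rep}(\mathrm{GL}_m(D))$ is equivalent to the principal block of a group $\prod_i\mathrm{GL}_{n_i}(D_i)$, where each $D_i$ is a central division algebra over a finite extension of $F$.*

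*Suppose the block has level zero and is attached to $n_1\rho_1+\dots+n_t\rho_t$, with the $\rho_i$ supercuspidal and pairwise inertially inequivalent. Then one may take these $n_i$, and $D_i$ of reduced degree $s(\rho_i)$ with residue field of cardinality $q(\rho_i)$.*

For $D=F$ this is due to Dat [D4] and Chinello [Ch]. For supercuspidal blocks it is [DS, Theorem 7.1]. Dat's level zero theorem holds over $\overline{\mathbb Z}_\ell$; we prove Theorem 1.3 over $R$ only.

**1.6.** Theorems 1.1 and 1.2 are proved in Sections 3 and 4. For Theorem 1.3 we follow Dat's idea of combining coefficient systems on the building with the Morita equivalences of Bonnafé and Rouquier [BR].

Two new difficulties arise because a uniformiser of $D$ acts on the residue field. First, it may move the supercuspidal representation of the finite group that defines the block. Section 6 removes this by an isomorphism of Hecke algebras. Second, when it fixes that representation, the Morita equivalences must commute coherently with both parabolic restriction and field automorphisms. Section 7 proves this geometrically. Section 8 concludes.

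## 2. Notation

**2.1.** Representations are smooth, with coefficients in $R$ unless stated otherwise. We identify a block of $\mathrm{rep}(G)$ with its set of irreducible objects. These sets are the classes of the equivalence relation generated by the existence of a non-split extension.

**2.2.** Fix a square root of $q$ in $\overline{\mathbb Z}_\ell$. Normalised parabolic induction is written $i_P$, or $\times$ for general linear groups. It commutes with semisimplified reduction mod $\ell$, written $\mathbf r_\ell$. For a finite $p$-group or a pro-$p$-group $U$, we write $e_U$ for the averaging idempotent.

## 3. Preliminaries and the decomposition theorem

In this section $G$ is arbitrary, and we prove Theorem 1.1.

**3.1.** We use the following results.

**Fact 3.1.**

1. *The category of smooth $\mathbb Z_\ell[G]$-modules is the product of its factors of given depth, and each factor has a finitely generated projective generator $\Pi$* [D2, Appendix].
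2. *The centre $\mathfrak z$ of such a factor is a finitely generated $\mathbb Z_\ell$-algebra, and $\Pi^K$ is a finite $\mathfrak z$-module for every compact open subgroup $K$* [DHKM, Theorem 1.2].
3. *An irreducible $\overline{\mathbb Q}_\ell$-representation is integral if and only if its cuspidal support is* [DHKM, Corollary 1.6].
4. *Over $\overline{\mathbb Q}_\ell$, the Bernstein centre separates cuspidal supports. If $\mu$ is an irreducible cuspidal representation of a Levi subgroup, then $i_P(\mu\psi)$ is irreducible for $\psi$ in a non-empty Zariski open set of unramified characters* [Be; Re, Chapter VI].

Fix a factor and put $A=\mathrm{End}(\Pi)^{\mathrm{op}}$. This algebra has no $\ell$-torsion and is finite over its centre $\mathfrak z$. The functor $\mathrm{Hom}(\Pi,-)$ identifies the factor with the category of $A$-modules, compatibly with extension of scalars. By (2), an $A$-stable lattice in a finite-dimensional module gives an admissible lattice in the corresponding representation.

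**3.2.** The next argument is taken from the proof of [DS, Proposition 3.23].

**Lemma 3.2.** *Two irreducible representations are linked if and only if both occur in $\mathbf r_\ell(i_P\mu)$ for some integral irreducible cuspidal representation $\mu$ of a Levi subgroup.*

*Proof.* Necessity follows from Fact 3.1(3). Conversely, the unramified characters with trivial reduction are Zariski dense. For one of them $i_P(\mu\psi)$ is irreducible, and it has the same reduction as $i_P\mu$. ∎

**3.3.** By the Nullstellensatz, simple $A\otimes R$-modules are finite-dimensional, so $\mathfrak z$ acts on each by a character. Decomposition into generalised eigenspaces proves (1)⇒(2). On an integral irreducible $\overline{\mathbb Q}_\ell$-representation $\mathfrak z$ acts by scalars, hence also on its reduction. This proves (3)⇒(2).

Fix $\omega:\mathfrak z\to R$, and let $S$ be the set of irreducible representations with character $\omega$. These are the simple modules of the finite-dimensional algebra $A\otimes_{\mathfrak z,\omega}R$, so $S$ is finite. It remains to prove the following.

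**Proposition 3.3.** *Let $S=S_1\sqcup S_2$ with both parts non-empty. Then there is a non-split extension, in one order or the other, between a member of $S_1$ and a member of $S_2$. Also, some member of $S_1$ is linked to some member of $S_2$.*

*Proof.* Let $\mathcal O\subset\overline{\mathbb Z}_\ell$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ whose residue field $\kappa$ contains $\omega(\mathfrak z)$ and splits $A\otimes_{\mathfrak z,\omega}\kappa$. Let $(\hat Z,\mathfrak m)$ be the completion of $\mathfrak z\otimes\mathcal O$ at the kernel of its map to $\kappa$, and put $\hat A=A\otimes_{\mathfrak z}\hat Z$. By flatness, $\hat A$ has no $\ell$-torsion and its centre is $\hat Z$. Its simple modules are indexed by $S$.

Lift the partition of $S$ to idempotents $e_1+e_2=1$ of $\hat A$. They are not central, because $\hat Z$ is local. After exchanging the indices if necessary, there is a non-zero $x\in e_1\hat Ae_2$.

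Suppose that all extensions between $S_1$ and $S_2$ split. The finite length module $\hat Ae_2/\mathfrak m^N\hat Ae_2$ has all its simple quotients in $S_2$, so it has no constituent in $S_1$ and is killed by $e_1$. Thus $x\in\bigcap_N\mathfrak m^N\hat A=0$, which is absurd. So there is a non-split extension of $\hat A$-modules. An extension of two non-isomorphic simple modules is killed by the maximal ideal of $\mathcal O$. Extending scalars from $\kappa$ to $R$ gives the first assertion.

Choose a maximal ideal $\mathfrak n$ of $\hat Z[1/\ell]$ containing the annihilator of $x$. Both $e_i$ are non-zero in $\hat A[1/\ell]_{\mathfrak n}$, hence non-zero modulo $\mathfrak n$ by Nakayama's lemma. Since $\hat Z$ is a complete local noetherian $\mathcal O$-algebra with residue field $\kappa$, the ideal $\mathfrak n$ comes from a local $\mathcal O$-homomorphism of $\hat Z$ to the integers of a finite extension.

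Therefore $\hat A\otimes_{\hat Z}\overline{\mathbb Q}_\ell$ has simple modules $N_1,N_2$ with $e_iN_i\ne0$. They have $\hat A$-stable lattices, and the reduction of $N_i$ has a constituent in $S_i$. The centre $\mathfrak z\otimes\overline{\mathbb Q}_\ell$ of $A\otimes\overline{\mathbb Q}_\ell$ acts on both by the same character. The two corresponding integral representations thus have the same cuspidal support, which is integral. Lemma 3.2 concludes. ∎

## 4. The case of $\mathrm{GL}_m(D)$

This section proves Theorem 1.2.

**4.1.** Let $\pi$ be irreducible cuspidal, over $R$ or $\overline{\mathbb Q}_\ell$. Type theory attaches to it finite fields $k_E\subset k_C$ and a cuspidal representation $\xi$ of some $\mathrm{GL}_{m'}(k_C)$. By definition $s(\pi)$ is the order of the stabiliser of $\xi$ in $\mathrm{Gal}(k_C/k_E)$, and $q(\pi)=|k_C|^{m'}$. The following results are due to Mínguez and Sécherre [MS1, §6; MS2, §3; MS3, §3].

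**Fact 4.1.** *Let $\rho$ be a supercuspidal $R$-representation.*

1. *The integer $\epsilon(\rho)$ is the order of $q(\rho)^{1/s(\rho)}$ mod $\ell$, and $\rho$ lifts to $\overline{\mathbb Q}_\ell$.*
2. *The cycle $C(\rho)$ is the supercuspidal support of a cuspidal $\pi$ with $s(\pi)=s(\rho)$ and $q(\pi)=q(\rho)^{o(\rho)}$. The supercuspidal support of any cuspidal non-supercuspidal representation is a multiple of a cycle.*
3. *If $\mu$ is integral cuspidal, then $\mathbf r_\ell(\mu)=\pi+\pi\nu+\dots+\pi\nu^{a-1}$, with $\pi$ cuspidal and $a=s(\pi)/s(\mu)$. If $a>1$, then $\pi\nu^a\simeq\pi$.*
4. *For a cuspidal $R$-representation $\pi$, the supercuspidal supports of $\pi$ and $\xi$ have the same number of terms. Every cuspidal lift of $\xi$ is attached to an integral cuspidal $\mu$ whose reduction contains $\pi$.*

**4.2.** We need one lifting statement; compare [MS3, Proposition 1.6].

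**Lemma 4.2.** *For $\pi$ cuspidal with support $C(\rho)$, there is an integral cuspidal $\mu$ whose reduction contains $\pi$ and has length $g(\rho)$.*

*Proof.* Write $s,\epsilon,g,o$ for the invariants of $\rho$. Let $k_1$ be the extension of $k_C$ of degree $m'$. In the Green–James parametrisation (see [MS4]), $\xi$ corresponds to a character $\theta$ of $k_1^\times$ of order prime to $\ell$, whose stabiliser in $\mathrm{Gal}(k_1/k_C)$ has order $o$. The cuspidal lifts of $\xi$ correspond to the $\mathrm{Gal}(k_1/k_C)$-regular characters $\theta\alpha$ with $\alpha$ of $\ell$-power order.

The stabiliser $\Gamma$ of $\theta$ in $\mathrm{Gal}(k_1/k_E)$ maps onto that of $\xi$, so $|\Gamma|=os=\mathrm{lcm}(\epsilon,s)$. It is generated by $x\mapsto x^{q_0}$, where $q_0=q(\rho)^{1/s}$ has order $\epsilon$ mod $\ell$. Hence $k_1^\times$ has a character $\alpha$ of order $\ell$, and the stabiliser of $\theta\alpha$ has index $\epsilon$ in $\Gamma$. Its order $s/g$ is prime to $o$, so it meets $\mathrm{Gal}(k_1/k_C)$ trivially. Thus $\theta\alpha$ is regular, and Fact 4.1(4) gives $\mu$ with $s(\mu)=s/g$. Apply Fact 4.1(3). ∎

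**4.3.** *Proof of Theorem 1.2.* Identify formal sums of the $\rho\nu^j$ with $\mathbb Z[X]/(X^\epsilon-1)$. Then $\Delta$ is multiplication by $1+X+\dots+X^{s-1}$.

(2)⇔(3). We have $(X-1)\Delta C(\rho)=(X^s-1)C(\rho)=0$, so the moves preserve $\Delta$. Conversely, work in one $\nu$-orbit, and let $u=\mathfrak s-\mathfrak s'$ be a difference of supports with $\Delta u=0$. Then $(X^s-1)u=0$, so $u$ is an integral combination of the distinct cycles $C(\rho\nu^j)$. Evaluation at $X=1$ shows that the coefficients sum to zero. Distinct cycles are disjoint. Hence $\mathfrak s$ and $\mathfrak s'$ are obtained from a common support by adding equally many cycles, which gives (3).

(1)⇒(2). By Theorem 1.1 and Lemma 3.2, it suffices to show that $\Delta\circ\mathrm{scusp}$ is constant on the constituents of $\mathbf r_\ell(\mu)$, for $\mu$ cuspidal. Use Fact 4.1(3) and assume $a>1$. If $\pi$ is supercuspidal, then $\epsilon(\pi)\mid a\mid s(\pi)$, so $\pi=C(\pi)$. In every case $\mathrm{scusp}\,\pi$ is therefore a multiple of a cycle, and its image under $\Delta$ is invariant under $\nu$.

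(3)⇒(1). Representations with the same supercuspidal support are linked, by Fact 4.1(1) and Lemma 3.2. A move changes nothing if $g(\rho)=1$. Otherwise, induce the representation $\mu$ of Lemma 4.2 together with lifts of the terms of $\mathfrak t$. The reduction has constituents with each of the $g(\rho)$ supports $\mathfrak t+C(\rho\nu^j)$. They are linked, so Theorem 1.1 applies. ∎

**4.4. Example.** Let $D$ be the quaternion algebra, $G=\mathrm{GL}_2(D)$, and $\ell$ an odd prime dividing $q^2+1$, for instance $q=2$ and $\ell=5$. The trivial character $\rho=1$ of $D^\times$ has $s=2$ and $\epsilon=4$, and $\ell$ does not divide $q(\rho)-1=q^2-1$.

A character of order $\ell$ of $\mathbb F_{q^4}^\times$ defines a cuspidal $\overline{\mathbb Q}_\ell$-representation of $\mathrm{GL}_2(\mathbb F_{q^2})$. It is not fixed by $\mathrm{Gal}(\mathbb F_{q^2}/\mathbb F_q)$, but its reduction is. Compact induction from $F^\times\mathrm{GL}_2(\mathcal O_D)$ gives an irreducible representation whose reduction has two constituents. Up to a common twist, their supports are $1+\nu^2$ and $\nu+\nu^3$. They lie in one block, whereas [DS, Theorem 6.2] separates them.

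One sees the gap in the proof of [DS, Proposition 3.23]. It applies Proposition 3.17 there, stated for supercuspidal representations, to representations that are only cuspidal.

In this example, non-cuspidal representations with these two supports are not linked. Indeed, by Fact 4.1(3), an irreducible $\overline{\mathbb Q}_\ell$-representation of $D^\times$ whose reduction contains $\nu^j$ has irreducible reduction. So chains are needed in Theorem 1.1(3).

## 5. Representations of level zero

**5.1.** Let $k$ be a finite field of characteristic $p$ with $Q$ elements, and $\mathsf G_m=\mathrm{GL}_m(k)$. A composition $\alpha$ of $m$, with zero parts allowed, defines an upper triangular parabolic subgroup $\mathsf P_\alpha=\mathsf L_\alpha\mathsf U_\alpha$. For a representation $A$ of $\mathsf G_m$ put $A_\alpha=e_{\mathsf U_\alpha}A$.

**Fact 5.1.**

1. *Representations of $\mathsf L_\alpha$ decompose according to supercuspidal support, compatibly with parabolic induction and restriction. The support of an irreducible cuspidal representation of $\mathsf G_m$ is a multiple of one supercuspidal representation* [MS4; DS, Appendix].
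2. *If $\mathsf U,\mathsf V$ are the unipotent radicals of two parabolic subgroups with a common Levi factor, then $e_{\mathsf V}:e_{\mathsf U}A\to e_{\mathsf V}A$ is bijective* [HL].

For $\xi$ supercuspidal of $\mathsf G_f$, let $z_m^\xi\in R\mathsf G_m$ be the central idempotent of the support $\xi+\dots+\xi$. It is zero unless $f\mid m$. If $z_\alpha^\xi$ denotes the tensor product over the parts of $\alpha$, then $z_m^\xi e_{\mathsf U_\alpha}=z^\xi_\alpha e_{\mathsf U_\alpha}$.

**Definition 5.2.** Let $\sigma$ be an automorphism of $k$. A *$\sigma$-cyclic module* is a representation $A$ of $\mathsf G_m$ with linear bijections $\tau_a:A_{(a,b)}\to A_{(b,a)}$, for all $a,b\geq0$ with $a+b=m$, such that:

- (C1) $\tau_a\circ\mathrm{diag}(x,y)=\mathrm{diag}(y,\sigma x)\circ\tau_a$ for $x\in\mathsf G_a$ and $y\in\mathsf G_b$;
- (C2) $\tau_{a+b}=\tau_b\tau_a$ on $A_{(a,b,c)}$ whenever $a+b+c=m$.

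These form a category $\mathrm{Cyc}(\mathsf G_m,\sigma)$. A subscript $\xi$ denotes the full subcategory where $A=z_m^\xi A$.

**5.2.** Let $G=\mathrm{GL}_m(D)$ and $K=\mathrm{GL}_m(\mathcal O_D)$, and let $K^1$ be the pro-$p$ radical of $K$. Let $k$ be the residue field of $D$, and $\sigma$ the automorphism of $k$ induced by conjugation by a uniformiser $\varpi$. Put
$$\gamma=\begin{pmatrix}0&1_{m-1}\\ \varpi&0\end{pmatrix},\qquad\text{so that}\qquad \gamma^a=\begin{pmatrix}0&1_b\\ \varpi1_a&0\end{pmatrix}.$$
The element $\gamma^a$ conjugates the preimage of $\mathsf U_{(a,b)}$ in $K$ onto that of $\mathsf U_{(b,a)}$. For any representation $V$ of $G$, the space $V^{K^1}$ with the operators $\gamma^a$ is thus a $\sigma$-cyclic module. We say that $V$ has level zero if it is generated by $V^{K^1}$.

**Proposition 5.3.** *This functor is an equivalence from level zero representations of $G$ to $\mathrm{Cyc}(\mathsf G_m,\sigma)$.*

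*Proof.* For a facet $x$ of the reduced building, let $G_x^+$ be the pro-$p$ radical of its parahoric subgroup. Lanard [La], extending Wang [Wa], proves that $V\mapsto(V^{G_x^+})_x$ is an equivalence from level zero representations to the category of equivariant coefficient systems $(\mathcal V_x)$ such that $\mathcal V_x\to\mathcal V_y$ is an isomorphism onto $\mathcal V_y^{G_x^+}$ for every vertex $y$ of $x$. Our functor factors through this one. We construct a quasi-inverse of the second factor.

Put $\Lambda_a=\gamma^{-a}\mathcal O_D^m$. Given $(A,\tau)$ and a lattice $\Lambda$, put $A_\Lambda=\{g\in G:g\Lambda_0=\Lambda\}\times^KA$. A pair $\Lambda\subset\Lambda'\subset\Lambda\varpi^{-1}$ has the form $g(\Lambda_0,\Lambda_a)$. Define
$$t_{\Lambda',\Lambda}[g,v]=[g\gamma^{-a},\tau_av],\qquad v\in A_{(a,m-a)}.$$
The stabiliser of $(\Lambda_0,\Lambda_a)$ is the preimage of $\mathsf P_{(a,m-a)}$, so (C1) makes this independent of $g$. A triple $\Lambda\subset\Lambda'\subset\Lambda''\subset\Lambda\varpi^{-1}$ is conjugate to some $(\Lambda_0,\Lambda_a,\Lambda_{a+b})$. Hence (C2) says that $t_{\Lambda'',\Lambda'}t_{\Lambda',\Lambda}=t_{\Lambda'',\Lambda}$ on the $G_x^+$-invariants, where $x$ is the facet spanned by the triple.

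A facet $x$ is a periodic lattice chain $(\Lambda^i)_{i\in\mathbb Z}$. Let $\mathcal V_x$ be the space of families $v_i\in A_{\Lambda^i}^{G_x^+}$ with $v_{i+1}=t_{\Lambda^{i+1},\Lambda^i}v_i$. Each projection $\mathcal V_x\to A_{\Lambda^i}^{G_x^+}$ is bijective. By the transitivity of $t$, omitting lattices defines face maps, and we obtain a coefficient system of the required kind.

Its component at $\Lambda_0$ gives back $(A,\tau)$. If $A$ came from a coefficient system, then $[g,v]\mapsto gv$ recovers that system. ∎

Every automorphism of a finite extension of the residue field of $F$, trivial on that residue field, arises in this way from a central division algebra over an unramified extension of $F$. One takes the corresponding cyclic algebra, whose reduced degree is the order of the automorphism.

## 6. Reduction to the Galois-stable case

Let $\rho$ be a level zero supercuspidal representation of $\mathrm{GL}_f(D)$. Its $K^1$-invariants are the sum of the $\sigma$-conjugates of a supercuspidal representation $\xi$ of $\mathsf G_f$. There are $h=\mathrm{ord}(\sigma)/s(\rho)$ of them, and this orbit characterises the inertial class of $\rho$ [DS, 3.7–3.8]. Let $m=nf$, and let $\mathrm{Rep}(G,\Omega)$ be the block of the inertial class of $n\rho$.

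**Proposition 6.1.** *The block $\mathrm{Rep}(G,\Omega)$ is equivalent to $\mathrm{Cyc}(\mathsf G_m,\sigma^h)_\xi$.*

We write $z=z_m^\xi$ and $z_\alpha=z_\alpha^\xi$. Let $\mathcal H$ be the Hecke algebra of $(G,K^1)$; it contains $R\mathsf G_m$.

**6.1. Lemma 6.2.** *The functor $V\mapsto zV^{K^1}$ is an equivalence from $\mathrm{Rep}(G,\Omega)$ to $z\mathcal Hz$-modules.*

*Proof.* Taking $K^1$-invariants is exact and commutes with parabolic induction. So $zV^{K^1}=0$ for $V$ irreducible outside the block. For $V$ irreducible in the block, the supports occurring in $A=V^{K^1}$ are sums of conjugates of $\xi$.

Suppose that $a\xi_1+\mathfrak t$ occurs, with $\xi_1\not\simeq\xi$ and $\xi_1$ absent from $\mathfrak t$. By Fact 5.1, the support $(a\xi_1,\mathfrak t)$ occurs in $A_{(af,m-af)}$. Applying $\tau_{af}$, we see that $a\,\sigma(\xi_1)+\mathfrak t$ occurs in $A$. Repeating this, we reach $n\xi$, so $zA\neq0$. Thus $\mathrm{ind}_K^G(zR\mathsf G_m)$ is a finitely generated projective generator of the block. ∎

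**6.2. Lemma 6.3.** *Let $\xi'\not\simeq\xi$ be supercuspidal and $y=z_a^{\xi'}\otimes z_b^{\xi}$. Let $\mathsf U=\mathsf U_{(a,b)}$, with opposite $\mathsf U^-$. Then $Q^{ab}e_{\mathsf U}e_{\mathsf U^-}e_{\mathsf U}\,y=e_{\mathsf U}\,y$.*

*Proof.* Let $g\notin\mathsf P=\mathsf P_{(a,b)}$. In the Mackey formula, the bimodule $e_{\mathsf U}R[\mathsf Pg\mathsf P]e_{\mathsf U}$ restricts to a Levi subgroup of type $(a-i,i,i,b-i)$ with $i>0$, exchanges the middle factors, and induces back. These factors carry $\xi'$ and $\xi$, so $ye_{\mathsf U}ge_{\mathsf U}y=0$. Now $y$ commutes with $e_{\mathsf U}$ and $e_{\mathsf U^-}$, and $\mathsf U^-\cap\mathsf P=1$. So only the identity of $\mathsf U^-$ contributes. ∎

**6.3.** We now transport vectors across walls, in the spirit of Morris [Mo]. For $x\in\mathbb R^m$, let $e_x$ be the idempotent of
$$G_x^+=\{g:\ \mathrm{val}_D(g_{ij}-\delta_{ij})>x_j-x_i\text{ for all }i,j\}.$$
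If each $\lfloor y_j-y_i\rfloor$ lies between $\lfloor x_j-x_i\rfloor$ and $\lfloor w_j-w_i\rfloor$, then
$$e_we_ye_x=e_we_x.\tag{6.1}$$
Indeed $G_y^+\subset G_w^+G_x^+$, by the Iwahori decomposition for a positive system making $w-x$ dominant.

Let $\alpha=(a_1,\dots,a_t)$, with zero parts dropped. Let $\mathcal F_\alpha$ be the set of $x$ that are constant on the blocks of $\alpha$, with values $x^1>\dots>x^t>x^1-h$. Its *walls* are the hyperplanes $x^i-x^j=c$, for $i<j$ and integers $0<c<h$.

Let $V\in\mathrm{Rep}(G,\Omega)$. The group $\prod_i\mathrm{GL}_{a_i}(\mathcal O_D)$ acts on $e_xV$ through $\mathsf L_\alpha$; put $V(x)=z_\alpha e_xV$. For $x,y\in\mathcal F_\alpha$ off the walls, let $\delta(x,y)$ count the walls separating them, a wall $x^i-x^j=c$ having weight $a_ia_j$. Define
$$t_{y,x}=Q^{\delta(x,y)/2}e_y:V(x)\to V(y).$$

**Lemma 6.4.** *We have $t_{w,y}t_{y,x}=t_{w,x}$. In particular these maps are bijective.*

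*Proof.* Using a gallery in the convex set $\mathcal F_\alpha$, we may assume that exactly one wall $x^i-x^j=c$ separates $y$ from $w$.

Conjugate by $\varpi^c$ on the $i$-th block. At a generic point of the common face we are then in the situation of Lemma 6.3 for $\mathsf G_{a_i+a_j}$, with $\xi'=\sigma^c(\xi)\not\simeq\xi$. Hence $t_{w,y}$ and $t_{y,w}$ are mutually inverse.

If $x$ is on the same side of the wall as $y$, then $\delta$ is additive and (6.1) gives the result. Otherwise that case gives $t_{y,x}=t_{y,w}t_{w,x}$, and we multiply by $t_{w,y}$. ∎

These maps are compatible with refinement. Let $\beta$ refine $\alpha$, and let $\eta$ be a small vector that is constant on the blocks of $\beta$ and strictly decreasing from one to the next within each block of $\alpha$. Then $e_{x+\eta}=e_xe_{\mathsf U_\beta\cap\mathsf L_\alpha}$ and $\delta(x+\eta,y+\eta)=\delta(x,y)$. So $t_{y+\eta,x+\eta}$ is the restriction of $t_{y,x}$.

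**6.4.** Define $\gamma_h\in G$ like $\gamma$, with $\varpi^h$ in place of $\varpi$. It acts on $\mathbb R^m$ by $x\mapsto(x_2,\dots,x_m,x_1-h)$. The element $\gamma_h^{a_1}$ maps $\mathcal F_{(a_1,\dots,a_t)}$ onto $\mathcal F_{(a_2,\dots,a_t,a_1)}$. Since $\sigma^h$ fixes $\xi$, it respects the spaces $V(x)$ and the maps $t$.

Choose $o_\alpha\in\mathcal F_\alpha$ close to $0$, and put $A'=zV^{K^1}$. Then $V(o_\alpha)=A'_\alpha$. Define
$$\tau'_a=t_{o_{(b,a)},\,\gamma_h^ao_{(a,b)}}\circ\gamma_h^a:A'_{(a,b)}\to A'_{(b,a)}.$$
This bijection satisfies (C1) for $\sigma^h$. On $A'_{(a,b,c)}$, compatibility with refinement and Lemma 6.4 give, with subscripts omitted,
$$\tau'_b\tau'_a=t\,\gamma_h^b\,t\,\gamma_h^a=t\,\gamma_h^{a+b}=\tau'_{a+b}.$$
We have thus defined a functor $\Psi:\mathrm{Rep}(G,\Omega)\to\mathrm{Cyc}(\mathsf G_m,\sigma^h)_\xi$.

**6.5.** Let $D'$ be a division algebra realising $(k,\sigma^h)$, and let $\mathcal H'$ be the analogue of $\mathcal H$ for $\mathrm{GL}_m(D')$. By Proposition 5.3 and (C1), $z$ is central in $\mathcal H'$, and the target of $\Psi$ is the category of $z\mathcal H'$-modules. Since $\Psi$ preserves underlying $\mathsf G_m$-modules, it is restriction along a homomorphism
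$$\psi:z\mathcal H'\to z\mathcal Hz$$
which is the identity on $zR\mathsf G_m$. We show that $\psi$ is bijective.

For $\lambda_1\ge\dots\ge\lambda_m$ in $\mathbb Z$, put $T_\lambda=e_0\varpi^\lambda e_0\in\mathcal H$, and define $T'_\lambda\in\mathcal H'$ likewise. By (6.1), $T_\lambda T_\mu=T_{\lambda+\mu}$. By (6.1) again,
$$e_0\gamma_h^ae_0=e_{o_{(b,a)}}\gamma_h^ae_{o_{(a,b)}},$$
and this acts on $A'$ as a non-zero multiple of $\tau'_ae_{\mathsf U_{(a,b)}}$. Removing a permutation matrix, we obtain
$$\psi(zT'_\lambda)\in R^\times\cdot zT_{h\lambda}z\tag{6.2}$$
for $\lambda=(1^a,0^b)$. We also see that these $T_{h\lambda}$ preserve $A'$. Multiplicativity then gives (6.2) for all $\lambda$.

The Cartan decomposition gives $\mathcal H=\bigoplus_\lambda\mathcal H_\lambda$, with $\mathcal H_\lambda=R\mathsf G_mT_\lambda R\mathsf G_m$. Let $\alpha$ record the multiplicities of the entries of $\lambda$. Computing the stabiliser of $K^1\varpi^\lambda K^1$ in $\mathsf G_m\times\mathsf G_m$ gives
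$$\mathcal H_\lambda\simeq R\mathsf G_me_{\mathsf U_\alpha^-}\otimes_{R\mathsf L_\alpha}e_{\mathsf U_\alpha}R\mathsf G_m,$$
where $\mathsf L_\alpha$ acts on the left factor through the blockwise automorphism $\sigma^\lambda$.

Consequently $z\mathcal H_\lambda z=0$ unless $\sigma^\lambda(z_\alpha)z_\alpha\ne0$, which forces $\lambda\in h\mathbb Z^m$. The same formula shows that $T'_\lambda\mapsto T_{h\lambda}$ defines an isomorphism of bimodules $\mathcal H'_\lambda\simeq\mathcal H_{h\lambda}$. With (6.2), this proves that $\psi$ is bijective, and Proposition 6.1 follows. ∎

## 7. The Galois-stable case

In this section $\xi$ is a supercuspidal representation of $\mathsf G_f$, and $\sigma$ is any automorphism of $k$ fixing $\xi$. Let $k'\subset\bar k$ be the extension of $k$ of degree $f$. Primes indicate subgroups of $\mathsf G'_n=\mathrm{GL}_n(k')$.

**Proposition 7.1.** *There is an extension $\sigma'$ of $\sigma$ to $k'$, of the same order as $\sigma$, such that $\mathrm{Cyc}(\mathsf G_{nf},\sigma)_\xi$ is equivalent to $\mathrm{Cyc}(\mathsf G'_n,\sigma')_1$. Here $1$ is the trivial character of $\mathsf G'_1$.*

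**7.1.** Let $\phi$ raise the coordinates of $\bar k^{nf}$ to the power $Q$. In the Grassmannian $\mathrm{Gr}_n$ of $n$-dimensional subspaces of $\bar k^{nf}$, consider the open subset
$$j:X_n=\{E:\ \bar k^{nf}=E\oplus\phi E\oplus\dots\oplus\phi^{f-1}E\}\hookrightarrow\mathrm{Gr}_n .$$
It has dimension $N_n=(f-1)n^2$. Let $Y_n\to X_n$ be the $\mathsf G'_n$-torsor of bases $v=(v_1,\dots,v_n)$ of $E$ such that
$$\phi^fv_i-v_i\in\phi E\oplus\dots\oplus\phi^{f-1}E\quad\text{for all }i.$$
A finite-dimensional representation $M$ of $\mathsf G_n'$ defines a $\mathsf G_{nf}$-equivariant local system $\mathcal L_M$ on $X_n$.

Let $\mathbf P=\mathbf L\mathbf U$ be the parabolic subgroup of type $(n,\dots,n)$ in $\mathbf{GL}_{nf}$, and $w$ the cyclic permutation of its blocks. The map $v\mapsto(v\,|\,\phi v\,|\cdots|\,\phi^{f-1}v)\mathbf U$ identifies $Y_n$ with the Deligne–Lusztig variety
$$\{g\mathbf U:\ g^{-1}\phi(g)\in\mathbf Uw\mathbf U\}.$$
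The inverse takes the first $n$ columns. The corresponding twisted Levi subgroup has $\mathsf G_n'$ as its group of rational points.

Let $\theta:k'^\times\to R^\times$ be a Green–James parameter of $\xi$. It has $f$ distinct conjugates over $k$, so the centraliser of the associated semisimple element is the dual of this Levi subgroup. Let $z'_n\in R\mathsf G'_n$ be the idempotent of the support $n\theta$. The idempotents $z'_n$ and $z^\xi_{nf}$ are those of the associated $\ell$-modular Lusztig series [D4, §2.1].

**Fact 7.2** ([BR, Theorem B′ and §11]).

1. *The complex $\mathrm R\Gamma_c(Y_n,R)z_n'$ is concentrated in degree $N_n$. Its cohomology induces a Morita equivalence between $R\mathsf G'_nz'_n$ and $R\mathsf G_{nf}z_{nf}^\xi$. The same holds over $\overline{\mathbb Z}_\ell$.*
2. *For $M=R\mathsf G'_nz'_n$, the extension by zero of $\mathcal L_M$ to the closure of $X_n$ in $\mathbf{GL}_{nf}/\mathbf P$ coincides with its derived direct image.*

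On this closure the flags satisfy $\phi E_i\subset E_{i+1}$. So the proper map $E_\bullet\mapsto E_1$ to $\mathrm{Gr}_n$ is an isomorphism over $X_n$. Moreover, every finite-dimensional $R\mathsf G'_nz'_n$-module has a right resolution by free modules of finite rank. Hence
$$j_!\mathcal L_M\simeq \mathrm Rj_*\mathcal L_M\qquad\text{whenever }M=z_n'M.\tag{7.1}$$
The same holds for products of these varieties.

Using a Tate twist, put
$$\Phi_n(M)=H_c^{N_n}(X_n,\mathcal L_M)\big((f-1)\tbinom n2\big),\qquad B_n=\Phi_n(R\mathsf G'_nz'_n).$$
By Fact 7.2(1), $\Phi_n=B_n\otimes_{R\mathsf G_n'}-$. This formula extends $\Phi_n$ to all $R\mathsf G'_nz'_n$-modules. For a composition $\alpha=(a_i)$ of $n$, let $\Phi_\alpha$ be the equivalence given by $\bigotimes_iB_{a_i}$.

**7.2.** Let $n=a+b$ and $\delta=(f-1)ab$. Write $\bar k^{nf}=W\oplus W^-$, using the first $af$ and the last $bf$ coordinates. Consider the closed subvarieties
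$$S=\{E:\dim E\cap W\ge a\},\qquad S^-=\{E:\dim E\cap W^-\geq b\}$$
of $\mathrm{Gr}_n$. Their intersection is $T=\mathrm{Gr}_a\times\mathrm{Gr}_b$.

Let $S_0$ and $S_0^-$ be their open subsets where equality holds. These are vector bundles $\mathrm{pr}:S_0\to T$ and $\mathrm{pr}^-:S_0^-\to T$ of rank $\delta$, with zero section $T$. The fibres at $(E_1,E_2)$ are $\mathrm{Hom}(E_2,W/E_1)$ and $\mathrm{Hom}(E_1,W^-/E_2)$. Both have codimension $\delta$ in $\mathrm{Gr}_n$, and they meet transversally.

Let $j_T:T^\circ=X_a\times X_b\hookrightarrow T$. If $E\in X_n$, the sum of the $\phi^i(E\cap W)$ for $0\le i<f$ is direct, so $\dim E\cap W\le a$. It follows that
$$Z:=S\cap X_n=\mathrm{pr}^{-1}(T^\circ),\qquad Z^-:=S^-\cap X_n=(\mathrm{pr}^-)^{-1}(T^\circ).$$

Over $Z$, the bases whose first $a$ vectors span $E\cap W$ reduce the torsor $Y_n$ to $\mathsf P'_{(a,b)}$. The quotient by $\mathsf U'=\mathsf U'_{(a,b)}$ is the pull-back of $Y_a\times Y_b$. Over $Z^-$ there is a similar reduction to the opposite parabolic subgroup. Let $\mathcal M$ and $\mathcal M^-$ be the local systems on $T^\circ$ defined by $e_{\mathsf U'}M$ and $e_{\mathsf U'^-}M$. Projection and inclusion give maps
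$$\mathcal L_M|_Z\to \mathrm{pr}^*\mathcal M,\qquad (\mathrm{pr}^-)^*\mathcal M^-\to\mathcal L_M|_{Z^-}.$$

Restrict to $Z$, apply the first map, then the trace map of $\mathrm{pr}$, then the Künneth isomorphism. Since $N_n=N_a+N_b+2\delta$ and $\binom n2=\binom a2+\binom b2+ab$, degrees and twists match. The result is $\mathsf P_{(af,bf)}$-equivariant, with $\mathsf U_{(af,bf)}$ acting trivially on the target. It therefore gives a natural map
$$\beta_{a,b}:\Phi_n(M)_{(af,bf)}\longrightarrow\Phi_{(a,b)}(M_{(a,b)}).$$
It extends to infinite-dimensional $M$ by direct limits.

**7.3. Lemma 7.3.** *The map $\beta_{a,b}$ is bijective.*

Dat [D4] obtains the compatibility he needs from the change-of-parabolic theorem of [BDR]. We use the explicit map above because it commutes with field automorphisms. The proof resembles hyperbolic localisation [Br].

*Proof.* We may assume $M$ finite-dimensional. Let $i$ and $i^-$ be the inclusions of $Z$ and $Z^-$ in $X_n$. The Gysin map of $Z^-$, the isomorphism (7.1) and restriction to $Z$ give morphisms on $\mathrm{Gr}_n$:
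$$\mathcal K^-:=\mathrm Rj_*i^-_*(\mathrm{pr}^-)^*\mathcal M^-(-\delta)[-2\delta]\longrightarrow \mathrm Rj_*\mathcal L_M\simeq j_!\mathcal L_M\longrightarrow j_!i_*\mathrm{pr}^*\mathcal M=:\mathcal K .$$
We claim that the composite is an isomorphism on hypercohomology.

Let $\iota:T\to\mathrm{Gr}_n$ be the inclusion. Since $\mathcal K^-$ is supported on $S^-$ and $\mathcal K$ on $S$, adjunction and base change factor the composite as
$$\mathcal K^-\to\iota_*\iota^*\mathcal K^-\xrightarrow{\ u\ }\iota_*\iota^!\mathcal K\to\mathcal K .$$

By smooth base change on $S_0^-$, we have $\iota^*\mathcal K^-=\mathrm Rj_{T*}\mathcal M^-(-\delta)[-2\delta]$. On hypercohomology the first arrow is restriction to the zero section of a vector bundle, so it is an isomorphism.

The sheaf $\mathcal K$ is the extension by zero of $\mathrm{pr}^*j_{T!}\mathcal M$ from $S_0$. So $\iota^!\mathcal K=j_{T!}\mathcal M(-\delta)[-2\delta]$, and on hypercohomology the third arrow is the inverse of the trace map of $\mathrm{pr}$.

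By (7.1) for $T^\circ$, the source of $u$ is also extended by zero from $T^\circ$. Over $T^\circ$, transversality identifies $u$ with the map induced by $e_{\mathsf U'}:e_{\mathsf U'^-}M\to e_{\mathsf U'}M$. This is bijective by Fact 5.1(2), which proves the claim. Hence $j_!\mathcal L_M\to\mathcal K$ is surjective on hypercohomology, and $\beta_{a,b}$ is surjective.

It remains to compare dimensions. Both sides are exact in $M$, and the decomposition map is surjective. By Fact 7.2(1) over $\overline{\mathbb Z}_\ell$, it suffices to compare the two sides on ordinary characters.

There $\Phi_n$ and $\Phi_{(a,b)}$ are Lusztig inductions, up to the same sign. Lusztig induction is transitive. For general linear groups it does not depend on the parabolic subgroup, since all class functions are uniform. Thus the maps $\Phi$ commute with Harish-Chandra induction. They are bijective isometries between the spaces of class functions cut out by our idempotents, so they also commute with its adjoint, Harish-Chandra restriction. ∎

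**7.4.** The maps $\beta$ have two further properties.

*Associativity.* If $n=a+b+c$, the two ways of composing them give the same isomorphism
$$\Phi_n(M)_{(af,bf,cf)}\simeq\Phi_{(a,b,c)}(M_{(a,b,c)}).\tag{7.2}$$
To see this, let $Z_{a,b,c}\subset X_n$ consist of the $E$ meeting the spans of the first $af$ and the first $(a+b)f$ basis vectors in dimensions $a$ and $a+b$. Write $Z_{a,b}$ for the variety $Z$ of 7.2. Then $Z_{a,b,c}$ is the preimage of $Z_{a,b}\times X_c$ in $Z_{a+b,c}$, and also that of $X_a\times Z_{b,c}$ in $Z_{a,b+c}$.

Trace maps have even degree and are compatible with base change and composition. So both composites consist of restriction to $Z_{a,b,c}$, the projection $M\to M_{(a,b,c)}$, and the trace map of $Z_{a,b,c}\to X_a\times X_b\times X_c$.

*Field automorphisms.* Since $\sigma$ fixes $\xi$ and $\theta$ is regular, exactly one extension $\sigma'$ of $\sigma$ to $k'$ fixes $\theta$. A power of $\sigma'$ that is trivial on $k$ is trivial, again by regularity. So $\sigma'$ has the same order as $\sigma$.

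Extend $\sigma'$ to $\bar k$. All the varieties and maps used to define $\beta_{a,b}$ are defined over $\mathbb F_p$. Transport of structure, including on the Tate twists, gives linear bijections $\Sigma_n$ of $B_n$ with
$$\Sigma_n(gxg')=\sigma(g)\,\Sigma_n(x)\,\sigma'(g').$$
Restriction, Künneth and trace maps are Galois equivariant. Hence, for any linear map $\varphi:M\to M_1$ with $\varphi(g'v)=\sigma'(g')\varphi(v)$,
$$\beta_{a,b}\circ(\Sigma_n\otimes\varphi)=(\Sigma_a\otimes\Sigma_b\otimes\varphi)\circ\beta_{a,b}.\tag{7.3}$$

**7.5.** *Proof of Proposition 7.1.* Let $M=z'_nM$ and $A=\Phi_n(M)$. Then $A_\alpha=0$ unless $f$ divides every part of $\alpha$. Given bijections $\tau'_a$ on $M$ satisfying (C1) for $\sigma'$, use $\beta_{a,b}$ and $\beta_{b,a}$ to define
$$\tau_{af}(x\otimes y\otimes v)=y\otimes\Sigma_ax\otimes\tau'_av,\qquad x\in B_a,\ y\in B_b,\ v\in M_{(a,b)}.$$
Since $\Phi_{(a,b)}$ is an equivalence, $\tau'\mapsto\tau$ is a bijection between the families satisfying (C1) on $M$ and those on $A$. For the same reason, a morphism commutes with $\tau'$ if and only if its image under $\Phi_n$ commutes with $\tau$.

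Now use (7.2). By naturality of $\beta$ and by (7.3),
$$\tau_{bf}\tau_{af}(x\otimes y\otimes w\otimes v)=w\otimes\Sigma_ax\otimes\Sigma_by\otimes\tau'_b\tau'_av,$$
$$\tau_{(a+b)f}(x\otimes y\otimes w\otimes v)=w\otimes\Sigma_ax\otimes\Sigma_by\otimes\tau'_{a+b}v .$$
So $\tau$ satisfies (C2) if and only if $\tau'$ does. Thus $\Phi_n$ gives an equivalence
$$\mathrm{Cyc}(\mathsf G'_n,\sigma')_\theta\simeq\mathrm{Cyc}(\mathsf G_{nf},\sigma)_\xi .$$
Finally, $\sigma'$ fixes $\theta$. Twisting by $\theta^{-1}\circ\det$, with the $\tau'_a$ unchanged, identifies the left side with $\mathrm{Cyc}(\mathsf G'_n,\sigma')_1$. ∎

## 8. The general case

**8.1.** Let $\Omega$ be the inertial class of $n_1\rho_1+\dots+n_t\rho_t$, with the $\rho_i$ pairwise inertially inequivalent. Let $L=G_1\times\dots\times G_t$ be the corresponding Levi subgroup of $G$, and $\Omega_L$ the class of $(n_1\rho_1,\dots,n_t\rho_t)$. We recall a standard reduction.

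**Lemma 8.1.** *Parabolic induction is an equivalence $\mathrm{Rep}(L,\Omega_L)\to\mathrm{Rep}(G,\Omega)$.*

*Proof.* Parabolic functors respect inertial supercuspidal supports. The left adjoint $r$ of $i_P$ is therefore the $\Omega_L$-component of the Jacquet functor, and it is exact.

In the geometric lemma [D1, 2.8], each non-trivial double coset moves a twist of some $\rho_i$ into a factor $G_j$ with $j\ne i$. It thus contributes nothing to $r\,i_P$, and the counit is an isomorphism.

An irreducible $\pi$ in the block embeds in a product of cuspidal representations. By Fact 4.1(2), each of them involves the inertial class of only one $\rho_i$. The product of two inertially inequivalent cuspidal representations is irreducible and independent of their order [MS1]. We may therefore sort the factors by $i$, and $r(\pi)\neq0$. So $r$ kills no non-zero object. The unit becomes an isomorphism after applying $r$, hence is one. ∎

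**8.2.** *Proof of Theorem 1.3.* The blocks in question have finitely generated projective generators, and our equivalences are $R$-linear. For a product of groups, the tensor product of such generators generates the product block, and its endomorphism algebra is the tensor product of theirs. Equivalences for the factors thus give an equivalence for the product.

By Chinello's theorem [Ch], every block of $\mathrm{Rep}(\mathrm{GL}_m(D))$ is equivalent to a level zero block of a product of inner forms of general linear groups over finite extensions of $F$. By Lemma 8.1, we are left with a level zero block attached to $n\rho$.

Proposition 6.1, followed by Proposition 7.1 applied to $\sigma^h$, identifies this block with $\mathrm{Cyc}(\mathrm{GL}_n(k'),\sigma')_1$. Here $|k'|=Q^f=q(\rho)$, and $\sigma'$ has order $\mathrm{ord}(\sigma^h)=s(\rho)$. Let $D_1$ be a division algebra realising $(k',\sigma')$, as at the end of Section 5. Proposition 6.1 for the trivial character of $D_1^\times$ identifies the same category with the principal block of $\mathrm{GL}_n(D_1)$. ∎
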